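\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\SL{\operatorname{SL}}
\def\GL{\operatorname{GL}}
\def\Diff{\operatorname{Diff}}
\def\Fix{\operatorname{Fix}}
\def\LE{\operatorname{LE}}
\def\supp{\operatorname{supp}}
\def\id{\operatorname{id}}
\def\cA{{\mathcal A}}
\def\cD{{\mathcal D}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cU{{\mathcal U}}
\def\FF{{\mathbb F}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}

\title[Lyapunov exponents in generic groups]{Lyapunov exponents in generic groups\\ of conservative diffeomorphisms}
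\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Ma\~n\'e-Bochi-Viana dichotomy holds for all the elements of the group generated by
a $C^1$-generic tuple of volume-preserving diffeomorphisms, whereas every random walk that generates a
non-abelian subgroup has a positive Lyapunov exponent almost everywhere. On surfaces other than the
torus, this determines exactly which random walks have zero exponents.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}\label{s.introduction}

A $C^1$-generic area-preserving diffeomorphism of a closed surface is Anosov or else has zero Lyapunov
exponents almost everywhere. This was announced by Ma\~n\'e~\cite{Man83} and established by
Bochi~\cite{Boc02}. In any dimension, Bochi, Viana~\cite{BV05} showed that generically the Oseledets
splitting is trivial or dominated along almost every orbit, and Avila, Crovisier,
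Wilkinson~\cite{ACW16} later proved that the domination is global.
Random compositions behave in the opposite way. Obata, Poletti~\cite{OP22} found that, on surfaces, the
integrated exponent of an independent random product is positive for a $C^1$-open and dense set of
tuples. Barrientos, Malicet~\cite{BM20} obtained positivity in any dimension, under an ergodicity
assumption.

Between these two situations lies the problem of iterating a fixed \emph{word} in several
diffeomorphisms. Dolgopyat, Fayad, Okunev~\cite{DFO} ask how much of the behavior of random products
survives when a long random word is repeated periodically. For $C^2$ surface maps that expand on
average, they prove that hyperbolicity and mixing estimates persist for a number of periods exponential
in the length of the word. As for the limit of infinitely many periods, the theorems of
\cite{Boc02,BV05} apply to the words that belong to a basis of the free group, and to their powers.
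As far as we know, the problem was open for all other words, starting with the commutator.

In this paper, we solve it in the $C^1$-generic setting. Our first result (Theorem~\ref{t.words})
is that the dichotomy of \cite{Boc02,BV05} holds for \emph{every} element of the group generated by a
generic tuple. The second one (Theorem~\ref{t.walks}) is that cyclic subgroups are the only place where
the exponents can vanish: every random walk that generates a non-abelian subgroup has a positive
exponent almost everywhere. This holds in any dimension, for all laws with finite first moment at once,
and with no ergodicity assumption.

The obstacle to Theorem~\ref{t.words} is that only the generators can be perturbed.
The method of \cite{Boc02,BV05} sends an expanding direction to a contracting one by modifying the map
during $m$ consecutive iterates, where $m\to\infty$ as the size of the perturbation goes to zero.
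The orbit must then be left undisturbed for a very long time. When a letter occurs several times in the
word, each such modification causes about $m$ unwanted ones, on other orbits, and any of those may
destroy the effect of an intended one. We get around this by building towers that have a definite
measure, independent of $m$, and miss all the unwanted modifications. The construction is
probabilistic, and relies on the malnormality of maximal cyclic subgroups of a free group.

\section{Statement of results}\label{s.statement}

Let $M$ be a closed connected orientable Riemannian manifold of dimension $d\ge 2$, and $\mu$ be its
normalized volume. Let $\cD=\Diff^1_\mu(M)$ be the group of $C^1$ diffeomorphisms that preserve $\mu$,
with the $C^1$ topology. Fix $k\ge 2$ and let $\FF$ be the free group on $a_1,\dots,a_k$, with word
length $|\cdot|$. Each $f=(f_1,\dots,f_k)\in\cD^k$ defines a homomorphism $\FF\to\cD$, $w\mapsto f_w$,
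that sends $a_j$ to $f_j$.

Given $g\in\cD$, let $\lambda_1(x)\ge\cdots\ge\lambda_d(x)$ be the Lyapunov exponents at an Oseledets
regular point $x$. If $\lambda_p(x)>\lambda_{p+1}(x)$, write $T_xM=E^p_x\oplus F^p_x$, where $E^p_x$ is the
sum of the Oseledets spaces of the first $p$ exponents and $F^p_x$ is the sum of the other ones.
The Oseledets splitting is \emph{trivial} at $x$ if there is no such $p$, that is, if all the exponents
vanish. Otherwise, it is \emph{dominated} at $x$ if for every such $p$ there is $m\ge 1$ such that
\begin{equation}\label{eq.dominated}
\|Dg^m_y\mid F^p_y\|\;\|(Dg^m_y\mid E^p_y)^{-1}\|\le \frac12
\quad\text{for every $y$ in the orbit of $x$.}
\end{equation}

\begin{main}\label{t.words}
For every $f$ in a residual subset of $\cD^k$ and every $w\in\FF$, the Oseledets splitting of $f_w$ is
trivial or dominated at $\mu$-almost every point. If $d=2$ then every $f_w$ is either Anosov or has
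zero Lyapunov exponents almost everywhere.
\end{main}

\begin{example}\label{ex.commutator}
Consider the automorphisms of the $2$-torus given by
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$.
For every nearby pair $(f_1,f_2)$, all positive words are Anosov, by the cone criterion.
The commutator of the two matrices has trace $-2$, and so $f_1f_2f_1^{-1}f_2^{-1}$ is never Anosov.
By Theorem~\ref{t.words}, for generic nearby pairs its exponents vanish almost everywhere.
\end{example}

Now let $\nu$ be a probability measure on $\FF$ with \emph{finite first moment}, meaning that
$\sum_w |w|\nu(w)<\infty$. The limit
$$
\lambda(\nu,x)=\lim_n\frac1n\log\|Df_{w_n\cdots w_1}(x)\|
$$
exists for $\nu^\NN\times\mu$-almost every $((w_n)_n,x)$, is non-negative, and depends on $x$ only
(see~\cite{Kif86}).

\begin{main}\label{t.walks}
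For every $f$ in a residual subset of $\cD^k$ the following holds. If $\nu$ has finite first moment and
its support generates a non-abelian subgroup of $\FF$, then $\lambda(\nu,x)>0$ for $\mu$-almost every $x$.
\end{main}

\begin{maincor}\label{c.surfaces}
Let $M$ be a surface other than the torus. For every $f$ in a residual subset of $\cD^k$, all the maps
$f_w$ have zero entropy with respect to $\mu$. Moreover, for every $\nu$ with finite first moment,
\begin{enumerate}
\item[(a)] $\lambda(\nu,\cdot)=0$ almost everywhere if $\supp\nu$ generates an abelian subgroup;
\item[(b)] $\lambda(\nu,\cdot)>0$ almost everywhere otherwise.
\end{enumerate}
\end{maincor}

Expansion on average is a $C^1$-open condition. So, on these surfaces, generic tuples that expand on
average have no word whose hyperbolicity survives indefinite repetition.

\begin{remark}\label{r.scope}
These are $C^1$-generic statements, and they do not decide the case of a given $C^2$ tuple, as
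considered in~\cite{DFO}. They do imply, in the setting of Corollary~\ref{c.surfaces}, that for any $n$
and $\delta>0$ there is a $C^1$-dense set of smooth tuples for which all words of length at most $n$ have
integrated exponent less than $\delta$. Indeed, this condition is open, and smooth maps are dense in
$\cD$ by~\cite{Avi10}. For $d\ge 3$ we do not prove that the domination in Theorem~\ref{t.words} is global.
\end{remark}

Section~\ref{s.words} describes how a word reacts to the perturbation of one letter.
The towers are built in Section~\ref{s.towers} and used in Section~\ref{s.lowering} to lower the
exponents. Theorem~\ref{t.words} follows in Section~\ref{s.proofA}.
In Section~\ref{s.families} we give an open condition that restricts the invariant families of
projective measures of a subgroup, and in Section~\ref{s.random} we show that it is dense.
Theorem~\ref{t.walks} and Corollary~\ref{c.surfaces} are deduced in Section~\ref{s.proofB}.

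\section{Perturbations of words}\label{s.words}

Fix a Riemannian distance on $TM$ and let $\cN_\epsilon$ be the set of $h\in\cD$ such that $Dh$ moves every
unit vector by less than $\epsilon$. These sets form a basis of neighborhoods of the identity.
A composition of finitely many elements of $\cN_\epsilon$ with disjoint supports is also in $\cN_\epsilon$.
Recall that $\cD^k$ is a Baire space, and that the continuity points of a semicontinuous function form
a residual set.

Let $w=b_\ell\cdots b_1$ be a non-trivial cyclically reduced word, and let $b=b_1$.
Given $f\in\cD^k$ and $h\in\cD$, denote by $f^h$ the tuple obtained by replacing $f_b$ with $f_b\circ h$,
and keeping the other $k-1$ generators. Define
\begin{equation}\label{eq.T}
T=\{b_{i-1}\cdots b_1: i>1 \text{ and } b_i=b\}\cup\{b_i\cdots b_1: b_i=b^{-1}\}.
\end{equation}
Since $b_\ell\neq b^{-1}$, the elements of $T$ are non-trivial and shorter than $w$.
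In particular, $T$ is disjoint from the cyclic group $\langle w\rangle$. Note also that $\#T\le\ell-1$.

\begin{lemma}\label{l.letter}
Let $h$ be the identity outside a compact set $S$, and let $P=\bigcup_{t\in T}f_t^{-1}(S)$.
If $S\cap P=\emptyset$ then $f^h_w=f_w\circ h$ on $M\setminus P$.
\end{lemma}

\begin{proof}
Let $x\notin P$ and $z=h(x)$. Either $z=x$ or $z\in S$, and so $z\notin P$.
We claim that $f^h_{b_i\cdots b_1}(x)=f_{b_i\cdots b_1}(z)$ for every $i$. For $i=1$ this is the definition.
At a later step, $h$ intervenes only if $b_i=b^{\pm1}$. If $b_i=b$ then $h$ is applied at
$f_{b_{i-1}\cdots b_1}(z)$, and if $b_i=b^{-1}$ then $h^{-1}$ is applied at $f_{b_i\cdots b_1}(z)$.
Neither point is in $S$, because $z\notin P$.
\end{proof}

We call $f$ \emph{essentially free} if $\mu(\Fix f_w)=0$ for every $w\neq 1$.
The next lemma is a measure-theoretic form of a classical argument (compare Ghys~\cite{Ghy01}).

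\begin{lemma}\label{l.free}
Essentially free tuples form a residual subset of $\cD^k$.
\end{lemma}

\begin{proof}
The functions $f\mapsto\mu(\Fix f_w)$ are upper semicontinuous. Let $f$ be a continuity point of all
of them, and suppose that $w\neq1$ is a shortest word with $\mu(\Fix f_w)>0$. Then $w$ is cyclically
reduced. Since the words in $T$ are shorter, there is $x$ in the support of $\mu\mid\Fix f_w$ with
$f_t(x)\neq x$ for all $t\in T$. Let $S$ be a closed ball around $x$, small enough that $S\cap P=\emptyset$.
Let $(h_\tau)_\tau$ be the flow of a smooth divergence-free vector field that is supported in $S$ and does
not vanish at $x$. Choose an open set $V$ with $x\in V\subset S$, and $\tau_0>0$, such that
$\tau\mapsto h_\tau(z)$ is injective on $[0,\tau_0]$ for every $z\in V$.

By Lemma~\ref{l.letter}, $g_\tau=f^{h_\tau}_w$ coincides with $f_w\circ h_\tau$ on $V$.
So the sets $V\cap\Fix g_\tau$, $\tau\in[0,\tau_0]$ are pairwise disjoint, and all but countably many have
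zero measure. As $\tau\to0$, the set $\Fix g_\tau\setminus V$ is contained in arbitrarily small
neighborhoods of the compact set $\Fix f_w\setminus V$. Hence
$$
\liminf_{\tau\to0}\mu(\Fix g_\tau)\le\mu(\Fix f_w\setminus V)<\mu(\Fix f_w),
$$
which contradicts continuity.
\end{proof}

\begin{remark}\label{r.separated}
If $f$ is essentially free and $\cT\subset\FF$ is finite, then the set of $x$ such that the points
$f_t(x)$, $t\in\cT$ are pairwise more than $r$ apart has measure converging to $1$ as $r\to0$.
\end{remark}

\section{Towers that avoid their translates}\label{s.towers}

The following proposition replaces the castles of \cite{Boc02,BV05}. What matters is that the
constant $100$ does not depend on $\Sigma$. The device of marking the atoms of a fine partition at
random is borrowed from Ab\'ert, Weiss~\cite{AW13}.

\begin{proposition}\label{p.tower}
Let $f$ be essentially free, $w\neq1$ not be a proper power, and $g=f_w$.
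Let $\Sigma\subset\FF\setminus\langle w\rangle$ be finite, $A\subset M$ be measurable with $\mu(A)>0$, and
$Z=\bigcup_{j\in\ZZ}g^j(A)$. For every large $N$ there is a compact set $W\subset A$ such that
\begin{enumerate}
\item[(a)] the sets $g^j(W)$, $|j|\le N$ are pairwise disjoint;
\item[(b)] $f_s(W)\cap g^j(W)=\emptyset$ for all $s\in\Sigma$ and $|j|\le N$;
\item[(c)] $\mu(W)\ge\mu(Z)/(100N)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $w$ is not a proper power, $\langle w\rangle$ is malnormal:
$s\langle w\rangle s^{-1}\cap\langle w\rangle=\{1\}$ for every $s\notin\langle w\rangle$.
Thus, given $s,s'\in\Sigma$, at most one integer $j$ satisfies $sw^j\in\langle w\rangle s'$: if $j'$ is
another one then $sw^{j-j'}s^{-1}\in\langle w\rangle$, and so $j=j'$. It follows that there is $\ell_0$ such
that the sets $\Sigma_i=\langle w\rangle\Sigma w^i$ satisfy
\begin{equation}\label{eq.cosets}
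\Sigma_i\cap\Sigma_{i'}=\emptyset\text{ whenever }|i-i'|>\ell_0.
\end{equation}
Clearly, they are all disjoint from $\langle w\rangle$.

Fix $J\ge 1$ such that $(1-2^{-\#\Sigma})^J\le1/2$. Let $Z_N$ be the set of $x\in Z$ for which there are $J$
times $i\in[0,N]$, pairwise more than $\ell_0$ apart, with $g^i(x)\in A$.
By Poincar\'e recurrence, $\mu(Z_N)>\frac34\mu(Z)$ for every large $N$. Fix such an $N$ and let
$$
\cT=\{w^j:|j|\le3N\}\cup\{w^jsw^i:|j|\le2N,\ s\in\Sigma,\ 0\le i\le N\}.
$$
By Remark~\ref{r.separated}, there are a finite measurable partition of $M$ and a set $Z'\subset Z_N$
with $\mu(Z')\ge\frac34\mu(Z)$ such that, for $x\in Z'$, the points $f_t(x)$, $t\in\cT$ lie in distinct atoms.

Mark the atoms independently, each with probability $q=1/(12N)$. Let $Q$ be the union of the marked
atoms, and $Q^*=\bigcup_{|j|\le2N}g^j(Q)$. We say that $x$ is \emph{successful} if
\begin{enumerate}
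\item[(i)] $x\in Q$ and $g^j(x)\notin Q$ for $0<|j|\le3N$, and
\item[(ii)] there is $i\in[0,N]$ such that $g^i(x)\in A$ and $f_s(g^i(x))\notin Q^*$ for all $s\in\Sigma$.
\end{enumerate}

Fix $x\in Z'$. The probability of (i) is $q(1-q)^{6N}\ge q/2$. For each of the $J$ times $i$ in the
definition of $Z_N$, the requirement in (ii) is that the atoms of the points $f_{w^jsw^i}(x)$, with
$|j|\le2N$ and $s\in\Sigma$, be unmarked. This has probability at least
$$
(1-q)^{(4N+1)\#\Sigma}\ge2^{-\#\Sigma}.
$$
The words involved belong to $\Sigma_i$. By \eqref{eq.cosets}, these $J$ events are independent of each
other, and they are also independent of (i). So $x$ is successful with probability at least $q/4$.
By Fubini, we may fix a marking for which the set of successful points has measure at least
$\frac34\mu(Z)\,q/4=\mu(Z)/(64N)$.

For each successful $x$, let $i(x)$ be the smallest time as in (ii). Let $W_0\subset A$ be the set of
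all the points $g^{i(x)}(x)$. Suppose that $g^{j+i(x)}(x)=g^{j'+i(x')}(x')$ with $x,x'$ successful and
$|j|,|j'|\le N$. Then $x'=g^n(x)$ with $n=j+i(x)-j'-i(x')$, and $|n|\le3N$. Since $x'\in Q$, condition (i)
forces $n=0$. Hence $x=x'$ and $j=j'$. This proves (a) for $W_0$, and also that
$x\mapsto g^{i(x)}(x)$ is injective, so that $\mu(W_0)\ge\mu(Z)/(64N)$.
The sets $g^j(W_0)$, $|j|\le N$ are contained in $Q^*$, while the sets $f_s(W_0)$ are disjoint from $Q^*$.
This gives (b). Finally, take $W$ to be a compact subset of $W_0$ with almost the same measure.
\end{proof}

\section{Lowering the exponents}\label{s.lowering}

Fix $1\le p<d$. For $g\in\cD$, write
$$
a_n(g,x)=\log\|\wedge^pDg^n_x\|
\quad\text{and}\quad
\Lambda_p(x)=\lambda_1(x)+\cdots+\lambda_p(x).
$$
By the subadditive ergodic theorem, $a_n(g,\cdot)/n\to\Lambda_p$ almost everywhere and in $L^1(\mu)$, and
$$
\LE_p(g)=\int\Lambda_p\,d\mu=\inf_n\frac1n\int a_n(g,x)\,d\mu(x).
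$$
In particular, $\LE_p$ is upper semicontinuous on $\cD$. Let $\Gamma_p(g)$ be the invariant set of
non-periodic regular points $x$ such that $\lambda_p(x)>\lambda_{p+1}(x)$ but \eqref{eq.dominated} fails
for every $m$. The goal of this section is:

\begin{proposition}\label{p.drop}
Let $f$ be essentially free, and let $w\neq1$ be cyclically reduced and not a proper power.
If $\mu(\Gamma_p(f_w))>0$ then the function $f'\mapsto\LE_p(f'_w)$ is discontinuous at $f$.
\end{proposition}

\subsection{Switching directions}

We use the following perturbation result of Bochi, Viana
\cite[Definition~2.10 and Proposition~3.1]{BV05}. Tangent spaces at nearby points are identified by
means of charts.

\begin{proposition}[Bochi, Viana]\label{p.switch}
Given $g\in\cD$, $\epsilon>0$ and $\kappa\in(0,1)$, every large $m$ has the following property.
Let $y$ be a non-periodic point and $T_yM=E\oplus F$ be a non-trivial splitting with
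$$
\|Dg^m_y\mid F\|\;\|(Dg^m_y\mid E)^{-1}\|\ge\frac12.
$$
Then there are linear isomorphisms $L_j:T_{g^j(y)}M\to T_{g^{j+1}(y)}M$, $0\le j<m$ such that
\begin{enumerate}
\item[(a)] $L_{m-1}\cdots L_0$ sends some non-zero vector of $E$ into $Dg^m_y(F)$;
\item[(b)] for every $\gamma>0$ and every sufficiently small closed ball $U$ centered at $y$, there are
$h\in\cN_\epsilon$, equal to the identity outside the disjoint union of the $g^j(U)$, $0\le j<m$, and a
measurable set $K\subset U$ with $\mu(K)>(1-\kappa)\mu(U)$, such that the derivative of $g\circ h$ at
$(g\circ h)^j(z)$ is $\gamma$-close to $L_j$ for all $z\in K$ and $0\le j<m$.
\end{enumerate}
\end{proposition}

Note that $h$ preserves each $g^j(U)$, because these sets are connected and $h$ fixes their boundaries.
The effect of (a) on exterior powers is as follows (compare \cite[Section~4]{BV05}).

\begin{lemma}\label{l.linear}
There are measurable functions $\Theta_N>0$ on $\Gamma_p(g)$ such that
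$$
\limsup_N\frac1N\log\Theta_N(y)\le2\Lambda_p(y)-\big(\lambda_p(y)-\lambda_{p+1}(y)\big)
$$
and, for every linear map $B:T_yM\to T_yM$ that sends a non-zero vector of $E^p_y$ into $F^p_y$,
$$
\big\|\wedge^p\big(Dg^N_y\,B\,Dg^N_{g^{-N}(y)}\big)\big\|\le\|\wedge^pB\|\,\Theta_N(y).
$$
\end{lemma}

\begin{proof}
Write $\wedge^pT_yM=V_y\oplus H_y$, where $V_y=\wedge^pE^p_y$ and $H_y$ is spanned by the exterior products
with at least one factor in $F^p_y$. Let $\pi^V$ and $\pi^H$ be the associated projections.
This splitting is invariant under $\cA^N=\wedge^pDg^N$. The exponent along $V$ is $\Lambda_p$, and the largest
one along $H$ is $\Lambda'=\Lambda_p-(\lambda_p-\lambda_{p+1})$. Define
$$
\Theta_N(y)=\|\cA^N_y\mid H_y\|\,\|\pi^V\cA^N_{g^{-N}(y)}\|+\|\cA^N_y\|\,\|\pi^H\cA^N_{g^{-N}(y)}\|.
$$
The hypothesis on $B$ implies that $\wedge^pB(V_y)\subset H_y$, and the second claim follows.
By the theorem of Oseledets, the norms of the projections are subexponential along the orbit, and the
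four factors grow at rates at most $\Lambda'$, $\Lambda_p$, $\Lambda_p$ and $\Lambda'$, respectively.
This gives the first claim.
\end{proof}

\subsection{An upper bound for the exponents}

\begin{lemma}\label{l.cut}
Let $g\in\cD$ satisfy $\|(\wedge^pDg)^{\pm1}\|\le e^C$. Let $X$ be a measurable set such that the
$g^j(X)$, $0\le j<n$ are pairwise disjoint, and let $Y$ be their union. Then, for every $L\ge1$,
$$
\LE_p(g)\le\int_Xa_n(g,x)\,d\mu+\int_{M\setminus Y}\frac{a_L(g,x)}{L}\,d\mu+3CL\mu(X).
$$
\end{lemma}

\begin{proof}
The sequence $a_r=a_r(g,\cdot)$ is subadditive and $|a_r|\le Cr$. Cut $[0,r)$ into blocks of length $L$
and two end pieces, and average over the $L$ possible positions of the cuts. This gives
\begin{equation}\label{eq.gap}
a_r(x)\le\frac1L\sum_{0\le i\le r-L}a_L(g^i(x))+2CL\le\frac1L\sum_{0\le i<r}a_L(g^i(x))+3CL.
\end{equation}
An orbit segment of length $R$ splits into complete passages through the tower $Y$, at most two
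incomplete ones, and gaps spent outside $Y$. Every gap, except possibly the last one, is followed by a
visit to $X$. Using \eqref{eq.gap} on the gaps, we get
$$
a_R\le\sum_{i=0}^{R-1}\psi\circ g^i+\operatorname{const},
\quad\text{where }\psi=(a_n+3CL)\,1_X+\frac{a_L}{L}\,1_{M\setminus Y}
$$
and the constant does not depend on $R$. Now integrate, divide by $R$ and let $R\to\infty$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.drop}}

Let $g=f_w$ and $\ell=|w|$. Fix $\epsilon_0>0$ and $C>0$ such that $\|(\wedge^pDG)^{\pm1}\|\le e^C$ whenever
$G=f^h_w$ or $G=g\circ h$ with $h\in\cN_{\epsilon_0}$. There are $\chi>0$ and $\Lambda\in[-C,C]$ such that the
invariant set
$$
Z=\{x\in\Gamma_p(g):\lambda_p(x)-\lambda_{p+1}(x)\ge10\chi\text{ and }|\Lambda_p(x)-\Lambda|\le\chi\}
$$
has positive measure. Let
$$
\Delta=\frac{\chi\mu(Z)}{200}\quad\text{and}\quad\kappa=\frac{\chi}{6C+3\chi}\le\frac13,
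$$
and fix $L$ such that $\|a_L(g,\cdot)/L-\Lambda_p\|_{L^1}\le\Delta/4$.
For every $\epsilon<\epsilon_0$ we will find $h\in\cN_\epsilon$ such that
\begin{equation}\label{eq.goal}
\LE_p(f^h_w)\le\LE_p(g)-\Delta/2.
\end{equation}
As $\Delta$ does not depend on $\epsilon$, this will prove the proposition.

\smallskip\noindent\emph{The tower.}
Fix $m$ as in Proposition~\ref{p.switch}. Let $A'$ be the set of $y\in Z$ at which the splitting
$E^p_y\oplus F^p_y$ satisfies the hypothesis of that proposition. By the definition of $\Gamma_p(g)$, every
orbit in $Z$ meets $A'$. By Lemma~\ref{l.linear}, the sets
$$
A_n=\{y\in A':\Theta_N(y)\le e^{N(2\Lambda-7\chi)}\text{ for all }N\ge n\}
$$
increase to $A'$. Fix $n$ such that the union of the iterates of $A=A_n$ has measure at least $\mu(Z)/2$.
With $T$ as in \eqref{eq.T}, let
$$
\Sigma=\{t^{-1}w^j:t\in T,\ 0\le j<m\}.
$$
This set is disjoint from $\langle w\rangle$, because $T$ is. Take $N>\max\{n,m,2Cm/\chi\}$ large enough that
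Proposition~\ref{p.tower} applies and
\begin{equation}\label{eq.N}
\frac{CL(m\ell+2)}{N}\le\frac\Delta4.
\end{equation}
We get a compact set $W\subset A$ with $\mu(W)\ge\mu(Z)/(200N)$. By compactness, parts (a) and (b) of
Proposition~\ref{p.tower} remain true for some open set $O\supset W$. We may suppose that
$\mu(O\setminus W)\le\kappa\mu(W)$.

\smallskip\noindent\emph{The perturbation.}
For $y\in W$, let $L_0,\dots,L_{m-1}$ be given by Proposition~\ref{p.switch}. Part (b) of that
proposition implies that $\|\wedge^pL_j\|\le e^C$. Thus $B=(Dg^m_y)^{-1}L_{m-1}\cdots L_0$ satisfies
$\|\wedge^pB\|\le e^{2Cm}<e^{N\chi}$, and Lemma~\ref{l.linear} yields
$$
\big\|\wedge^p\big(Dg^{N-m}_{g^m(y)}\,L_{m-1}\cdots L_0\,Dg^N_{g^{-N}(y)}\big)\big\|<e^{2N(\Lambda-3\chi)}.
$$
The inequality is strict. So, choosing $\gamma$ small, for every sufficiently small closed ball
$U\subset O$ centered at $y$, the corresponding $h$ and $K$ satisfy
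\begin{equation}\label{eq.small}
a_{2N}(g\circ h,g^{-N}(z))\le2N(\Lambda-3\chi)\quad\text{for every }z\in K.
\end{equation}

By the Vitali covering theorem, finitely many pairwise disjoint such balls cover all of $W$ except for
measure $\kappa\mu(W)$. From now on, let $U$ be the union of these balls, $K$ be the union of the
corresponding subsets, and $h$ be the composition of the corresponding maps. These maps have disjoint
supports. Hence $h\in\cN_\epsilon$, and \eqref{eq.small} still holds. Moreover,
\begin{equation}\label{eq.U}
\mu(U)\ge\mu(W)/2,\quad\mu(U\setminus W)\le2\kappa\mu(U)\quad\text{and}\quad\mu(U\setminus K)\le\kappa\mu(U).
\end{equation}
Define
$$
X=g^{-N}(U),\quad Y=\bigcup_{-N\le j<N}g^j(U),\quad S=\bigcup_{0\le j<m}g^j(U).
$$
Then $\mu(Y)=2N\mu(U)\ge\mu(Z)/200$, and $h$ is the identity outside $S\subset Y$. The set
$$
P=\bigcup_{t\in T}f_t^{-1}(S)=\bigcup_{s\in\Sigma}f_s(U)
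$$
is disjoint from $Y$, by the choice of $O$. So, by Lemma~\ref{l.letter}, the map $g'=f^h_w$ coincides
with $g\circ h$ on a neighborhood of $Y$, and with $g$ outside $S\cup P$.
In particular, $Y$ is also a tower for $g'$, with base $X$ and height $2N$.

\smallskip\noindent\emph{The estimate.}
By \eqref{eq.small} and \eqref{eq.U}, using the bound $a_{2N}\le2NC$ outside $g^{-N}(K)$,
$$
\int_Xa_{2N}(g',x)\,d\mu\le\mu(Y)\big(\Lambda-3\chi+\kappa(2C+3\chi)\big).
$$
The function $\Lambda_p$ is $g$-invariant, at least $\Lambda-\chi$ on $W$, and at least $-C$ everywhere. So,
$$
\int_Y\Lambda_p\,d\mu=2N\int_U\Lambda_p\,d\mu\ge\mu(Y)\big(\Lambda-\chi-4\kappa C\big).
$$
By the choice of $\kappa$, it follows that
\begin{equation}\label{eq.inside}
\int_Xa_{2N}(g',x)\,d\mu\le\int_Y\Lambda_p\,d\mu-\chi\mu(Y)\le\int_Y\Lambda_p\,d\mu-\Delta.
\end{equation}
Next, $\mu(S\cup P)\le m\ell\mu(U)\le m\ell/(2N)$, and the functions $a_L(g',\cdot)$ and $a_L(g,\cdot)$ agree
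outside $\bigcup_{0\le i<L}g^{-i}(S\cup P)$. Therefore,
\begin{equation}\label{eq.outside}
\int_{M\setminus Y}\frac{a_L(g',x)}{L}\,d\mu\le\int_{M\setminus Y}\Lambda_p\,d\mu+\frac\Delta4+\frac{CLm\ell}{N}.
\end{equation}
Finally, $3CL\mu(X)\le2CL/N$. Applying Lemma~\ref{l.cut} to $g'$, and using \eqref{eq.N},
\eqref{eq.inside} and \eqref{eq.outside}, we obtain \eqref{eq.goal}. \qed

\section{Proof of Theorem~\ref{t.words}}\label{s.proofA}

By Lemma~\ref{l.free} and semicontinuity, a generic $f$ is essentially free and is a continuity point of
all the functions $f'\mapsto\LE_p(f'_w)$. Let $w\neq1$ be cyclically reduced and not a proper power.
By Proposition~\ref{p.drop}, $\mu(\Gamma_p(f_w))=0$ for every $p$. Periodic points have zero measure, and so
the Oseledets splitting of $f_w$ is trivial or dominated almost everywhere.
This property is preserved under taking powers and under conjugation in $\cD$.
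Every non-trivial element of $\FF$ is conjugate to a power of such a word, and so the first claim follows.

Now let $d=2$. We argue as in \cite{Boc02}. Let $D_m(g)$ be the set of $x\in M$ for which there are lines
$E,F\subset T_xM$ such that
$$
\|Dg^m\mid Dg^j(F)\|\le\frac12\,\|Dg^m\mid Dg^j(E)\|\quad\text{for every }j\in\ZZ.
$$
This condition is closed in $(g,x)$. Hence $D_m(g)$ is compact and $g\mapsto\mu(D_m(g))$ is upper
semicontinuous. Since $g$ preserves area, $D_m(g)$ is a hyperbolic set. A $C^2$ volume-preserving
diffeomorphism with a hyperbolic set of positive measure is Anosov (Bochi, Viana~\cite{BV04}), and smooth
maps are dense in $\cD$ (Avila~\cite{Avi10}).

Given $w$, let $\cU_w$ be the interior of the set of $f$ such that $f_w$ is not Anosov.
By the previous paragraph, each function $f\mapsto\mu(D_m(f_w))$ vanishes on a dense subset of $\cU_w$, and
so it vanishes on a residual subset of $\cU_w$. The set of $f$ such that $f_w$ is Anosov is open, and its
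union with $\cU_w$ is dense. Thus, generically, either $f_w$ is Anosov or $\mu(D_m(f_w))=0$ for all $m$.
By the first claim, almost every point with non-zero exponents belongs to some $D_m(f_w)$.
This proves the second claim. \qed

\section{Invariant families of measures}\label{s.families}

Let $H$ be a subgroup of $\FF$ and $Z\subset M$ be a measurable set invariant under every $f_s$, $s\in H$.
An \emph{$H$-invariant family over $Z$} is a measurable family of probability measures $\eta_x$ on the
projective spaces $\PP T_xM$, $x\in Z$ such that
$$
Df_s(x)_*\eta_x=\eta_{f_s(x)}\quad\text{for every $s\in H$ and almost every $x\in Z$.}
$$
Vanishing exponents produce such families, by the Invariance Principle. The fact that, over a
non-invertible base, this gives a criterion for positivity which is stable under merely continuous
perturbations of the cocycle is due to Viana, Yang~\cite{VY19}; see \cite{OP22,BM20} for derivative
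cocycles. Here we use an explicit open condition, a variant of the expansion on average of
Dolgopyat, Krikorian~\cite{DK07}.

Given a finite set $\cS\subset\FF$, let $M_\cS(f)$ be the set of $x\in M$ such that every non-zero
$v\in T_xM$ satisfies
$$
\#\{s\in\cS:\|Df_s(x)v\|\le\|v\|\}<d.
$$
By compactness of the unit spheres, this condition is open in $(f,x)$.
So $f\mapsto\mu(M_\cS(f))$ is lower semicontinuous.

\begin{lemma}\label{l.majority}
Let $\cS=\cS^{-1}\subset H$ have $4d$ elements. If there is an $H$-invariant family over $Z$ then
$\mu(Z)\le4\mu(M\setminus M_\cS(f))$.
\end{lemma}

\begin{proof}
Let $c_s(x)$ be the $\eta_x$-measure of the set of directions $v$ with $\|Df_s(x)v\|\le\|v\|$.
If $Df_s$ expands $v$ then $Df_{s^{-1}}$ contracts its image. Thus, by invariance,
$c_s(x)+c_{s^{-1}}(f_s(x))\ge1$ almost everywhere in $Z$. Integrating and summing over $\cS$,
$$
\int_Z\sum_{s\in\cS}c_s\,d\mu\ge2d\,\mu(Z).
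$$
The integrand is less than $d$ on $M_\cS(f)$ and at most $4d$ elsewhere. Hence
$2d\mu(Z)\le d\mu(Z)+4d\mu(M\setminus M_\cS(f))$.
\end{proof}

\section{Random perturbations}\label{s.random}

\begin{proposition}\label{p.dense}
Let $H$ be a non-abelian subgroup of $\FF$ and $\delta\in(0,1)$. The tuples $f$ such that
$\mu(M_\cS(f))>1-\delta$ for some $\cS=\cS^{-1}\subset H$ with $4d$ elements form an open and dense subset
of $\cD^k$.
\end{proposition}

Openness follows from semicontinuity. By Lemma~\ref{l.free}, it is enough to fix an essentially free $f$
and $\epsilon>0$, and to find $h_1,\dots,h_k\in\cN_\epsilon$ such that $f'=(f_j\circ h_j)_j$ is in the set.
We will choose the $h_j$ at random. Their derivatives will act as independent noise along the edges of
the Cayley tree of $\FF$.

\subsection{The noise}

Fix a finite atlas of volume-preserving charts such that the derivatives of the charts and of their
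inverses are bounded by some $C_0$. Choose $\beta<1$ with $4d(1-\beta)\le\delta/8$, and let $I\subset(0,1)^d$ be
a closed cube of volume $\beta$.

For $B\in\SL(d,\RR)$ close to the identity, there is a volume-preserving diffeomorphism $\phi_B$ of
$[0,1]^d$, equal to the identity near the boundary, such that $D\phi_B=B$ on $I$. It depends continuously
on $B$ in the $C^1$ topology, and $\phi_{\id}=\id$. Indeed, the linear vector field defined by $\log B$ is
divergence-free, and so it is given by the differential of a $(d-2)$-form. Multiply this form by a
cut-off function equal to $1$ near $I$, and take the time-one map.

Let $\theta_0$ be the normalized Haar measure on a small symmetric compact neighborhood of the identity
in $\SL(d,\RR)$. We take it small enough that the maps $h_j$ built in Section~\ref{ss.realization}
belong to $\cN_\epsilon$ when $r$ is small. This depends only on $\epsilon$, $\beta$ and the atlas.
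Let $B$ have law $\theta_0$, and let $y$ be independent of $B$ and uniform in $[0,1]^d$.
Denote by $\theta^\pm$ the law of $D(\phi_B^{\pm1})(y)$. Since $I$ and $\phi_B(I)$ have volume $\beta$,
\begin{equation}\label{eq.mixture}
\theta^\pm=\beta\theta_0+(1-\beta)\theta_1^\pm
\end{equation}
for some compactly supported probability measures $\theta_1^\pm$.

Let $\hat G$ be the group of matrices with determinant $\pm1$. The next lemma is a standard use of
non-amenability (compare Virtser~\cite{Vir79}).

\begin{lemma}\label{l.escape}
Let $G=A_nB_n\cdots A_1B_1A_0$, where the $A_i\in\hat G$ are fixed and the $B_i$ are independent, each with
law $\theta^+$ or $\theta^-$. For every $R$, the probability that $\|G\|\le R$ goes to zero as $n\to\infty$,
uniformly in the $A_i$.
\end{lemma}

\begin{proof}
On a non-amenable locally compact group, convolution by a symmetric probability measure whose support
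generates the group has $L^2$ norm less than $1$ (Berg, Christensen~\cite{BC74}). This applies to $\theta_0$
on $\SL(d,\RR)$. Let $\pi$ be the left regular representation of $\hat G$. Its restriction to $\SL(d,\RR)$ is
the sum of two copies of the regular one. So, by \eqref{eq.mixture}, there is $\rho<1$ with
$\|\pi(\theta^\pm)\|\le\rho$. By independence, the expectation of $\pi(G)$ has norm at most $\rho^n$.

The set $Q=\{A\in\hat G:\|A\|\le R\}$ is compact. Let $V\subset\hat G$ be a compact neighborhood of the
identity, and denote Haar measure by $|\cdot|$. Then $\langle\pi(G)1_V,1_{QV}\rangle$ is non-negative, and it
equals $|V|$ if $G\in Q$. Hence $G\in Q$ with probability at most $\rho^n(|QV|/|V|)^{1/2}$.
\end{proof}

\subsection{The linear model}

Consider the Cayley tree of $\FF$, whose edge $(j,t)$ joins $t$ to $a_jt$. Since $H$ is non-abelian, it
contains pairwise non-commuting elements $u_1,\dots,u_{2d}$. For $N\ge1$, let
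$$
\cS=\{u_i^{N},u_i^{-N}:1\le i\le2d\},
$$
and let $\cT$ be the subtree formed by the paths from $1$ to the elements of $\cS$. As $N\to\infty$, these
elements converge to $4d$ distinct ends of the tree. So there is $n_0$, independent of $N$, such that any
two of the paths have at most their first $n_0$ edges in common.

Attach independent random matrices to the edges of $\cT$. The law is $\theta^+$ if the edge $(j,t)$ is
crossed from $t$ to $a_jt$ when moving away from $1$, and $\theta^-$ otherwise. Attach also to each edge a
fixed matrix $A\in\hat G$ with $\|A^{\pm1}\|\le C_1$, where $C_1=C_0^2\max_j\|Df_j^{\pm1}\|$. For $s\in\cS$, let
$G_s$ be the ordered product of all these matrices along the path from $1$ to $s$. On each edge, the
random matrix acts first in the case of $\theta^+$, and last in the case of $\theta^-$.

\begin{lemma}\label{l.model}
If $N$ is large then, for any choice of the fixed matrices, the following event has probability less
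than $\delta/2$:
\begin{equation}\label{eq.bad}
\text{there is a unit vector $v$ such that $\|G_sv\|\le C_0^2$ for at least $d$ elements $s\in\cS$.}
\end{equation}
\end{lemma}

\begin{proof}
Write $G_s=G'_sB_sC_s$, where $B_s$ is the random matrix on the $(n_0+1)$-st edge of the path.
The $B_s$ are independent of each other and of all the $C_s$ and $G'_s$. The $C_s$ lie in a compact subset
of $\hat G$ that does not depend on $N$. Choose measurably a unit vector $e_s$ such that
$\|G'_su\|\ge\|G'_s\|\,|\langle u,e_s\rangle|$ for all $u$, and let $\zeta_s=C_s^TB_s^Te_s$. Then
$$
\|G_sv\|\le C_0^2\quad\Longrightarrow\quad|\langle v,\zeta_s\rangle|\le C_0^2/\|G'_s\|.
$$
Let $\sigma$ be the minimum of the smallest singular values of the matrices formed by $d$ of the vectors
$\zeta_s$. The event \eqref{eq.bad} implies that
\begin{equation}\label{eq.sigma}
\sigma\le\sqrt d\,C_0^2\big/\min_s\|G'_s\|.
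\end{equation}

By \eqref{eq.mixture}, outside an event of probability at most $4d(1-\beta)\le\delta/8$, all the $B_s$ are
drawn from $\theta_0$. Condition on this, and on the $C_s$ and $G'_s$. Then the $\zeta_s$ are independent.
Their laws are absolutely continuous, because $\SL(d,\RR)$ is transitive on $\RR^d\setminus\{0\}$.
So $\sigma>0$ almost surely. The conditional probability that $\sigma\le\tau$ is an upper semicontinuous
function of $(C_s,e_s)_s$, which ranges in a compact set, and it decreases to zero as $\tau\to0$.
By Dini's theorem, there is $\tau>0$, independent of $N$, for which it is always at most $\delta/8$.
By Lemma~\ref{l.escape}, if $N$ is large then $\min_s\|G'_s\|\le\sqrt d\,C_0^2/\tau$ with probability at most
$\delta/8$. Thus \eqref{eq.sigma} has probability at most $3\delta/8$.
\end{proof}

\subsection{Proof of Proposition~\ref{p.dense}}\label{ss.realization}

Fix $N$ as in Lemma~\ref{l.model}. By Remark~\ref{r.separated}, there are finitely many disjoint open
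sets, which we call \emph{cells}, and a set $M'$ with $\mu(M')>1-\delta/4$, such that for $x\in M'$ the points
$f_t(x)$, with $t$ a vertex of $\cT$, lie in distinct cells. We take each cell inside one of the charts,
and use that chart to represent points and vectors in the cell.

Let $r>0$ be small. For each $j\in\{1,\dots,k\}$ and each cell, choose independently a matrix $B$ with law
$\theta_0$ and a uniform point $y_0\in[0,r]^d$. On every cube $c+[0,r]^d$ with $c\in y_0+r\ZZ^d$ that is
contained in the cell, define
$$
h_j(y)=c+r\,\phi_B\big((y-c)/r\big).
$$
Let $h_j$ be the identity elsewhere. Then $h_j\in\cN_\epsilon$, and $h_j\to\id$ uniformly as $r\to0$.
At any given point of a cell whose distance to the boundary is more than $r\sqrt d$, the derivative of
$h_j^{\pm1}$ has law $\theta^\pm$.

Let $f'=(f_j\circ h_j)_j$ and fix $x\in M'$. We compute the points $f'_t(x)$ by crossing the edges of $\cT$ in
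order of their distance from $1$. When crossing the edge $(j,t)$, we apply $h_j$ or $h_j^{-1}$ at a point
that converges to $f_t(x)$ as $r\to0$, uniformly in the random choices. For small $r$, this point is
well inside the cell of $f_t(x)$. It is determined by the edges crossed before, and those use other
pairs (generator, cell), by the definition of $M'$. Therefore, the derivatives of the $h_j^{\pm1}$ met
along $\cT$ are independent, with the laws prescribed in the linear model.
The remaining factors in $Df'_s(x)$ converge to the derivatives of the $f_j^{\pm1}$ along the unperturbed
orbit. So, as $r\to0$, the matrices representing $(Df'_s(x))_{s\in\cS}$ converge in law to $(G_s)_{s\in\cS}$,
for a suitable choice of the fixed matrices.

If $x\notin M_\cS(f')$ then these matrices satisfy \eqref{eq.bad}, which is a closed condition.
By Lemma~\ref{l.model}, the upper limit as $r\to0$ of the probability that $x\notin M_\cS(f')$ is at most
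$\delta/2$. By Fubini and Fatou, the expectation of $\mu(M\setminus M_\cS(f'))$ is less than $\delta$ for small
$r$. So some choice of the $h_j$ satisfies $\mu(M_\cS(f'))>1-\delta$. \qed

\section{Proof of Theorem~\ref{t.walks}}\label{s.proofB}

Take $f$ in the intersection of the sets given by Proposition~\ref{p.dense}, over all $\delta=1/n$ and all
non-abelian subgroups with two generators. There are countably many of those, and every non-abelian
subgroup contains one. By Lemma~\ref{l.majority}, no non-abelian subgroup admits an invariant family
over a set of positive measure.

We use the Invariance Principle in the form due to Ledrappier~\cite{Led86} (see also
\cite[Theorem~7.2]{Via14}). Let $\Phi$ be a measure-preserving map, possibly non-invertible, of a standard
probability space, and let $A$ be a $\GL(d,\RR)$-valued cocycle over $\Phi$ with $\log\|A^{\pm1}\|$ integrable.
Suppose that the extremal Lyapunov exponents coincide almost everywhere. Then, for every invariant
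probability measure of the projective cocycle that projects down to the base measure, the conditional
measures satisfy $A(\xi)_*\eta_\xi=\eta_{\Phi(\xi)}$ almost everywhere.

Let $\nu$ be as in the theorem, and $H$ be the subgroup generated by its support. The set
$Z=\{x:\lambda(\nu,x)=0\}$ is $H$-invariant, up to zero measure. Suppose that $\mu(Z)>0$, and let $\mu_Z$ be
the normalized restriction of $\mu$. The probability measures on $\PP TM$ that project down to $\mu_Z$ form
a compact convex set, preserved by the continuous operator $\eta\mapsto\sum_w\nu(w)(Df_w)_*\eta$.
Let $\eta$ be a fixed point, and $\{\eta_x\}$ be its disintegration. Consider the map
$$
\Phi\big((w_n)_n,x\big)=\big((w_{n+1})_n,f_{w_1}(x)\big)
$$
on $(\FF^\NN\times Z,\nu^\NN\times\mu_Z)$, and the cocycle $Df_{w_1}(x)$, written in a measurable orthonormal
frame. The integrability condition holds because $\nu$ has finite first moment. Since volume is
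preserved and the largest exponent is zero, all the exponents vanish. The measure $\nu^\NN\times\eta$ is
invariant under the projective cocycle, and its conditional measures are the $\eta_x$. Thus
$$
Df_w(x)_*\eta_x=\eta_{f_w(x)}\quad\text{for every $w\in\supp\nu$ and almost every $x\in Z$.}
$$
Then the same holds for every $w\in H$, and so $\{\eta_x\}$ is an $H$-invariant family over $Z$.
This contradiction proves Theorem~\ref{t.walks}. \qed

\begin{proof}[Proof of Corollary~\ref{c.surfaces}]
Take $f$ as in Theorems~\ref{t.words} and~\ref{t.walks}. Since $M$ carries no Anosov diffeomorphism, every
$f_w$ has zero exponents almost everywhere. By the Ruelle inequality, it has zero entropy.
Part (b) is Theorem~\ref{t.walks}. In case (a), $\supp\nu$ is contained in a cyclic group
$\langle w\rangle$ with $w\neq1$, and so $w_n\cdots w_1=w^{j_n}$ for some integer $j_n$.
Since $|j|\le|w^j|$ for all $j$, the law of large numbers gives that $j_n=O(n)$ almost surely.
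As $\log\|Df_w^j(x)\|=o(|j|)$ when $j\to\pm\infty$, for almost every $x$, we conclude that $\lambda(\nu,x)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AW13}
M.~Ab\'ert and B.~Weiss,
\emph{Bernoulli actions are weakly contained in any free action},
Ergodic Theory Dynam. Systems \textbf{33} (2013).

\bibitem{Avi10}
A.~Avila,
\emph{On the regularization of conservative maps},
Acta Math. \textbf{205} (2010).

\bibitem{ACW16}
A.~Avila, S.~Crovisier and A.~Wilkinson,
\emph{Diffeomorphisms with positive metric entropy},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{124} (2016).

\bibitem{BM20}
P.~G.~Barrientos and D.~Malicet,
\emph{Extremal exponents of random products of conservative diffeomorphisms},
Math. Z. \textbf{296} (2020).

\bibitem{BC74}
C.~Berg and J.~P.~R.~Christensen,
\emph{On the relation between amenability of locally compact groups and the norms of convolution operators},
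Math. Ann. \textbf{208} (1974).

\bibitem{Boc02}
J.~Bochi,
\emph{Genericity of zero Lyapunov exponents},
Ergodic Theory Dynam. Systems \textbf{22} (2002).

\bibitem{BV04}
J.~Bochi and M.~Viana,
\emph{Lyapunov exponents: how frequently are dynamical systems hyperbolic?},
in Modern dynamical systems and applications, Cambridge Univ. Press, 2004.

\bibitem{BV05}
J.~Bochi and M.~Viana,
\emph{The Lyapunov exponents of generic volume-preserving and symplectic maps},
Ann. of Math. \textbf{161} (2005).

\bibitem{DFO}
D.~Dolgopyat, B.~Fayad and A.~Okunev,
\emph{Long-time stochasticity for periodic iterations of random surface maps},
arXiv:2610.42083.

\bibitem{DK07}
D.~Dolgopyat and R.~Krikorian,
\emph{On simultaneous linearization of diffeomorphisms of the sphere},
Duke Math. J. \textbf{136} (2007).

\bibitem{Ghy01}
\'E.~Ghys,
\emph{Groups acting on the circle},
Enseign. Math. \textbf{47} (2001).

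\bibitem{Kif86}
Yu.~Kifer,
\emph{Ergodic theory of random transformations},
Birkh\"auser, 1986.

\bibitem{Led86}
F.~Ledrappier,
\emph{Positivity of the exponent for stationary sequences of matrices},
in Lyapunov exponents, Lecture Notes in Math. \textbf{1186}, Springer, 1986.

\bibitem{Man83}
R.~Ma\~n\'e,
\emph{Oseledec's theorem from the generic viewpoint},
in Proceedings of the International Congress of Mathematicians, Warsaw, 1983.

\bibitem{OP22}
D.~Obata and M.~Poletti,
\emph{Positive exponents for random products of conservative surface diffeomorphisms and some skew products},
J. Dynam. Differential Equations \textbf{34} (2022).

\bibitem{Via14}
M.~Viana,
\emph{Lectures on Lyapunov exponents},
Cambridge Univ. Press, 2014.

\bibitem{VY19}
M.~Viana and J.~Yang,
\emph{Continuity of Lyapunov exponents in the $C^0$ topology},
Israel J. Math. \textbf{229} (2019).

\bibitem{Vir79}
A.~D.~Virtser,
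\emph{On products of random matrices and operators},
Theory Probab. Appl. \textbf{24} (1979).

\end{thebibliography}

\end{document}
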